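\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathcal D}
\newcommand{\LL}{\mathcal L}
\newcommand{\PP}{\mathcal P}
\newcommand{\Si}{\Sigma}
\newcommand{\ep}{\varepsilon}
\newcommand{\sh}[1]{\par\medskip\noindent\textbf{#1}\par\nobreak\smallskip\noindent\ignorespaces}

\begin{document}

\title[Fillable contact structures on Seifert manifolds]{Fillable contact structures on Seifert rational homology spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which contact structures on a Seifert rational homology sphere with base $S^2$ are symplectically fillable. It follows that no Brieskorn homology sphere with reversed orientation bounds a symplectic rational homology ball. This proves Gompf's conjecture on pseudoconvex embeddings for that orientation.
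\end{abstract}

\maketitle

\section{Introduction and statement of results}

A contact $3$--manifold which bounds a symplectic $4$--manifold is tight, but a tight one need not bound. The gap between the two notions was first seen on a Seifert manifold~\cite{EH2}, and it is a basic problem to say exactly which contact structures on Seifert manifolds are fillable. We solve this problem for rational homology spheres fibering over $S^2$.

Let $M(e_0)$ be the boundary of the disk bundle over $S^2$ with Euler number $e_0$. Given $r_1,\dots,r_n\in\Q\cap(0,1)$, let
\[
M=M(e_0;r_1,\dots,r_n)
\]
be obtained by surgery on $n$ fibers of $M(e_0)$ with coefficients $-1/r_i$, and put $e(M)=e_0+\sum r_i$. We assume throughout that $n\geq3$ and $e(M)\neq0$. Then $M$ is a rational homology sphere, so its weak symplectic fillings can be deformed to strong ones~\cite{OO,El}, and we simply speak of \emph{fillable} contact structures. Write
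\[
\frac1{r_i}=[a_{i,1},\dots,a_{i,\ell_i}]
=a_{i,1}-\cfrac{1}{a_{i,2}-\cdots},\qquad a_{i,j}\geq2.
\]
The manifold $M$ bounds the star--shaped plumbing $X_M$ with central weight $e_0$ and weights $-a_{i,j}$ on the $i$--th leg. Our starting point is the following theorem, which Lisca and Mati\'c deduced from work of McCarthy and Wolfson~\cite{McW}. It holds with no restriction on $n$ or $e(M)$.

\begin{thm}[{\cite[Corollary~2.2]{LM}}]\label{t:LM}
There is a symplectic form on $X_M$ which weakly fills every positive contact structure transverse to the Seifert fibration of $M$.
\end{thm}

The \emph{twisting} of a Legendrian regular fiber is its contact framing, measured against the framing given by nearby fibers. We write $t(\xi)=0$ if some contact structure isotopic to $\xi$ has a Legendrian regular fiber of twisting zero. Otherwise $t(\xi)<0$ denotes the largest twisting which occurs.

Structures with $t(\xi)<0$ were studied by Ghiggini~\cite{Gh} and Massot~\cite{Mas}. Cavallo and Matkovi\v c~\cite{CM2} have classified them and shown that they are fillable. The case $t(\xi)=0$ is understood when $n=3$. Then there are no tight structures if $e_0\leq-2$~\cite{Wu}, all tight structures are Stein fillable if $e_0\geq0$~\cite{GLS}, and for $e_0=-1$ the fillable ones were found by Matkovi\v c~\cite{Mat}, following Lecuona and Lisca~\cite{LL}. For arbitrary $n$, none is fillable if $e(M)<0$~\cite{CM1}. There remains the case $n\geq4$, $e(M)>0$. Here $M$ contains essential tori and carries infinitely many tight structures with $t(\xi)=0$.

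To state the answer we use surgery presentations of the kind considered in~\cite{LS}. Give $M(e_0)$ the contact structure supported by the open book whose page is an annulus and whose monodromy is the $e_0$--th power of the right--handed Dehn twist. The cores of the pages are Legendrian fibers of twisting zero. Choose $n$ of them, $K_1,\dots,K_n$, coherently oriented. Let $L_{i,1}$ be $K_i$ stabilized $a_{i,1}-1$ times. For $j>1$ let $L_{i,j}$ be a push--off of $L_{i,j-1}$ stabilized $a_{i,j}-2$ times. We call the resulting link a \emph{diagram} $\D$, and the knots $L_{i,1},\dots,L_{i,\ell_i}$ its $i$--th \emph{leg}. Legendrian surgery on $\D$ gives a contact structure $\xi_\D$ on $M$ with $t(\xi_\D)=0$.

Let $m$ be the largest index such that all the stabilizations used for $L_{i,1},\dots,L_{i,m}$ are positive. Set $r_i^+=1/[a_{i,1},\dots,a_{i,m}]$, or $r_i^+=0$ if there is no such index. Define $r_i^-$ in the same way with negative stabilizations. Then $r_i^\pm\leq r_i$, and at least one of $r_i^+,r_i^-$ is zero.

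\begin{defi}
A diagram is \emph{matched} if there are at least $-e_0$ disjoint pairs of indices $(i,j)$ with
\[
r_i^++r_j^-\geq1.
\]
In particular, every diagram is matched when $e_0\geq0$.
\end{defi}

Our main result is the following.

\begin{thm}\label{t:main}
A positive contact structure $\xi$ on $M$ is fillable if and only if one of the following holds:
\begin{enumerate}
\item[\rm(a)] $t(\xi)<0$;
\item[\rm(b)] $\xi$ is contactomorphic to $\xi_\D$ for a matched diagram $\D$.
\end{enumerate}
In case {\rm(a)}, $\xi$ is weakly filled by a symplectic form on $X_M$. In case {\rm(b)}, $\xi$ is planar and Stein fillable. If $\D$ is not matched, then $\xi_\D$ is not fillable.
\end{thm}

\begin{cor}\label{c:pairs}
Suppose $e(M)>0$. The following are equivalent:
\begin{enumerate}
\item[\rm(a)] $M$ carries a fillable contact structure with $t(\xi)=0$;
\item[\rm(b)] $M$ bounds a Stein domain with $b_2^+=0$;
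\item[\rm(c)] there are at least $-e_0$ disjoint pairs $\{i,j\}$ with $r_i+r_j\geq1$.
\end{enumerate}
If they fail, then $b_2^+(X)-b_1(X)$ is odd for every symplectic filling $X$ of every contact structure on $M$.
\end{cor}

For example, $M(-2;r_1,r_2,r_3,r_4)$ with $r_1\geq\dots\geq r_4$ satisfies (c) exactly when $r_1+r_4\geq1$ and $r_2+r_3\geq1$.

Our main application concerns the Brieskorn homology spheres $\Si=\Si(p_1,\dots,p_n)$, $n\geq3$, oriented as singularity links. Gompf~\cite[Conjecture~3.3]{Go} conjectured that neither $\Si$ nor $-\Si$ has a pseudoconvex embedding in $\C^2$. Mark and Tosun~\cite{MT1} proved this for $-\Si(2,3,12k+1)$. Alfieri, Cavallo and Matkovi\v c~\cite{ACM} ruled out rational homology ball fillings of $-\Si$ when $n=3$, and when $n\geq4$ for contact structures without half convex Giroux torsion. We obtain the statement for $-\Si$ with no restriction.

\begin{cor}\label{c:brieskorn}
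Let $\Si\neq S^3$ be a Brieskorn homology sphere.
\begin{enumerate}
\item[\rm(a)] A contact structure on $\Si$ or on $-\Si$ is fillable if and only if $t(\xi)<0$.
\item[\rm(b)] No contact structure on $-\Si$ has a rational homology ball as a symplectic filling. In particular, $-\Si$ has no pseudoconvex embedding in $\C^2$.
\item[\rm(c)] With neither orientation is $\Si$ a hypersurface of contact type in standard symplectic $\R^4$.
\end{enumerate}
\end{cor}

For the singularity orientation, (c) is a theorem of Mark and Tosun~\cite{MT2}, which we use. Together with~\cite{CM2}, part (a) classifies the fillable contact structures on all Seifert homology spheres. We do not address pseudoconvex embeddings of $\Si$ with the singularity orientation, and we do not decide when two matched diagrams give the same contact structure.

The plan of the proof comes from~\cite{LM}. There a contact structure is filled by the plumbing, the filling is closed up, and successive blow--downs turn a $4$--dimensional constraint into a condition on continued fractions. We first extend Theorem~\ref{t:LM} to all structures with $t(\xi)<0$. Closing up $X_M$ then restricts every other filling, and this is what excludes rational homology balls. When $t(\xi)=0$ we attach handles to a hypothetical filling until the singular fibers disappear. This forces $\xi$ to be planar, so that Wendl's theorem~\cite{We1} can take the place of the adjunction inequality. We then count holes, in the manner of~\cite{PV,Mat}, to split the problem into problems about two legs. These are solved by blowing down. The normal form of Proposition~\ref{p:normal} and the splitting of Lemma~\ref{l:split} are the steps which allow arbitrary $n$ and $e_0$.

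Section~\ref{s:fill} treats the case $t(\xi)<0$. Section~\ref{s:inv} reduces the case $t(\xi)=0$ to diagrams. Section~\ref{s:proof} contains the proofs of Theorem~\ref{t:main} and of its corollaries.

\section{Symplectic fillings}\label{s:fill}

On the boundary of a neighborhood of the $i$--th singular fiber, we give \emph{slope} $s$ to the curve with surgery coefficient $-1/s$. The meridian has slope $r_i$ in $M$ and slope $0$ in $M(e_0)$. The regular fiber has slope $\infty$, and it meets a curve of slope $b/q$ in $q$ points. Intervals in $\Q\cup\{\infty\}$ are traversed in the increasing direction.

A tight solid torus with convex boundary is \emph{standard} if it has two dividing curves, each meeting the meridian once. It is then a standard neighborhood of its Legendrian core. We use two facts from the classification of tight solid tori~\cite{Ho1,DG}.

\begin{enumerate}
\item[(T1)] A tight solid torus with meridian $r$ and dividing slope $s$ contains, for each $s'\in(r,s]$, a boundary--parallel convex torus with two dividing curves of slope $s'$.
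\item[(T2)] Let $V'$ be standard, with meridian $r'$ and dividing slope $s$, and let $r\in(r',s)$. Every tight solid torus with meridian $r$ and the same boundary as $V'$ is obtained by contact $(-\rho)$--surgery on the core of $V'$, for some $\rho>0$.
\end{enumerate}
Write $\rho=[c_1,\dots,c_\ell]$ with $c_1\geq1$ and $c_j\geq2$ for $j>1$. The surgery in (T2) is Legendrian surgery on $\ell$ successive push--offs of the core, the first stabilized $c_1-1$ times and the $j$--th a further $c_j-2$ times. After handle slides its trace is a linear chain of $2$--handles with framings $-c_1,\dots,-c_\ell$, the first measured against the contact framing of the core.

Fillability in the next proposition is known~\cite{CM2}, and the first step of the proof is the normal form of Giroux~\cite{Gi} and Massot~\cite{Mas}. We give the argument because we need to identify the filling.

\begin{prop}\label{p:plumbing}
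If $t(\xi)<0$, then $X_M$ carries a symplectic form weakly filling $(M,\xi)$.
\end{prop}

\begin{proof}
Write $t(\xi)=-t$. The structure $\xi$ is tight, since an overtwisted disk would allow us to increase the twisting of a fiber at will. After an isotopy, some regular fiber has a fibered neighborhood $\nu=D^2\times\R/2\pi\Z$ on which $\xi$ is the kernel of
\begin{equation}\label{e:model}
\operatorname{Re}(e^{it\theta}dz).
\end{equation}
All the fibers in $\nu$ are Legendrian.

Choose $n-1$ disjoint vertical annuli which cut the exterior of $\nu$ into $n$ solid tori, each containing one singular fiber, and make them convex. No dividing arc on them is boundary--parallel, for otherwise Legendrian realization would give a regular fiber of twisting greater than $-t$. By Giroux's flexibility theorem we may assume that the annuli are ruled by Legendrian fibers. Then their union with $\nu$ has a neighborhood $N$ fibered by Legendrian circles over a planar surface $P$, and
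\[
M=N\cup V_1\cup\dots\cup V_n
\]
with each $V_i$ a solid torus. The torus $\partial V_i$ is convex, and its dividing set meets each fiber in $2t$ points.

Let $s_i$ be the dividing slope of $V_i$. A convex torus with two dividing curves of slope $b/q$ carries a Legendrian fiber of twisting $-q$. By (T1), every slope in $(r_i,s_i]$ therefore has denominator at least $t$. It follows that $\partial V_i$ has two dividing curves and that $s_i=b_i/t>r_i$ is in lowest terms.

Suppose $t\geq2$. Let $r_i'$ be the largest fraction below $s_i$ whose denominator is less than $t$, and call its denominator $t'$. Then $r_i'$ is a Farey neighbor of $s_i$, and $0\leq r_i'\leq r_i$. Replace $V_i$ by the standard solid torus $V_i'$ with meridian $r_i'$ and dividing slope $s_i$. In terms of the meridian $\mu$ and the dividing curve $\lambda$ of $V_i'$, the regular fiber is $t\mu+t'\lambda$. Now the form~\eqref{e:model} is invariant under
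\[
(z,\theta)\longmapsto(e^{-2\pi it/t'}z,\ \theta+2\pi/t').
\]
The quotient of $\nu$ by this map is a standard solid torus, Seifert fibered by Legendrian circles, with regular fiber $t\mu+t'\lambda$. Thus the Legendrian fibration of $N$ extends over $V_i'$.

We obtain a contact structure $\ker\alpha$ tangent to the Seifert fibration of $M'=M(e_0;r_1',\dots,r_n')$, where zero entries are omitted. Let $\eta$ be a $1$--form which is positive on the fibers. For small $\ep>0$ the contact structure $\ker(\alpha+\ep\eta)$ is transverse to the fibers and isotopic to $\ker\alpha$. By Theorem~\ref{t:LM} it is weakly filled by $X_{M'}$. By (T2), $(M,\xi)$ is obtained from it by Legendrian surgery, and the filling extends over the corresponding $2$--handles~\cite{EH2}.

To identify the result, let $1/r_i'=[a_1,\dots,a_m]$, with $m=0$ if $r_i'=0$. The core of $V_i'$ is a meridian of the last unknot of the $i$--th leg of $X_{M'}$, or of the central unknot if $m=0$. The Farey neighbors of $r_i'$ above it are the numbers $1/[a_1,\dots,a_m,c]$ with $c\geq1$, so this meridian has contact framing $-c$ for some $c\geq1$. Hence the new handles prolong the leg by vertices of weight at most $-2$. The prolonged leg is the continued fraction expansion of $1/r_i$, so the filling is $X_M$.

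Suppose finally that $t=1$. Then $N$ is the unit cotangent bundle of $P$. Replacing each $V_i$ by the standard solid torus with meridian $\infty$ gives the contact boundary of the Stein $1$--handlebody $P\times D^2$. We recover $V_i$ by (T2), with
\[
\rho=b_i-r_i=[b_i,a_{i,1},\dots,a_{i,\ell_i}].
\]
The first handle of each chain has framing of slope $0$, so these $n$ handles turn $P\times D^2$ into the disk bundle bounded by $M(e_0)$. The other handles form the legs of $X_M$.
\end{proof}

\begin{cor}\label{c:parity}
If $e(M)>0$ and $t(\xi)<0$, then $b_2^+(X)-b_1(X)$ is odd for every symplectic filling $X$ of $(M,\xi)$.
\end{cor}

\begin{proof}
Deform $X$ and the filling $X_M$ of Proposition~\ref{p:plumbing} to strong fillings, and close up both with the same concave cap~\cite{EH1}. On a closed symplectic $4$--manifold $1-b_1+b_2^+$ is even. Since $M$ is a rational homology sphere, $b_1$ and $b_2^+$ are additive under these gluings. Therefore
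\[
b_2^+(X)-b_1(X)\equiv b_2^+(X_M)-b_1(X_M)\pmod2.
\]
Over $\Q$, the intersection form of $X_M$ is the sum of the negative definite forms of the legs and the form $\langle e(M)\rangle$. Hence $b_2^+(X_M)=1$, while $b_1(X_M)=0$.
\end{proof}

\section{$S^1$--invariant structures}\label{s:inv}

An $S^1$--invariant contact structure on $M(e_0)$ determines a multicurve $\Gamma\subset S^2$, the set of points whose fibers are Legendrian. These fibers have twisting zero. We recall three facts, due to Lutz~\cite{Lu}, Giroux~\cite[\S4]{Gi} and Honda~\cite[\S4]{Ho2}.

\begin{enumerate}
\item[(I1)] If $\Gamma$ is a single circle, the structure is equivariantly contactomorphic to the one supported by the annular open book of the introduction. The fibers over $\Gamma$ correspond to the cores of the pages.
\item[(I2)] If $\Gamma$ is disconnected, the structure is overtwisted.
\item[(I3)] Let $P$ be a compact surface with nonempty boundary. A tight contact structure on $P\times S^1$ whose boundary is convex with vertical dividing curves is isotopic to an $S^1$--invariant one.
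\end{enumerate}

We also need the standard open book for a negative contact surgery~\cite{Et1,LS}. We write $\tau_\gamma$ for the right--handed Dehn twist along $\gamma$. Suppose that Legendrian knots $K_1,\dots,K_n$ are homologically nontrivial curves on distinct pages of a supporting open book $(F_0,\phi_0)$. Form knots $L_{i,j}$ from them as in the introduction. Each stabilization of a knot is realized by stabilizing the open book along a boundary--parallel arc and sliding the knot over the new boundary component. We call this component a \emph{hole}. The sign of the stabilization is determined by the side of the knot on which the hole lies. Legendrian surgery on all the $L_{i,j}$ is then supported by $(F,\phi)$, where $F$ is $F_0$ with the holes added and
\begin{equation}\label{e:monodromy}
\phi=\phi_0\prod_h\tau_h\prod_{i,j}\tau_{L_{i,j}}.
\end{equation}
Here $h$ runs over the holes, and the last product is taken in the order of the pages.

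\begin{prop}\label{p:normal}
If $\xi$ is fillable and $t(\xi)=0$, then $\xi$ is contactomorphic to $\xi_\D$ for some diagram $\D$.
\end{prop}

\begin{proof}
Taking push--offs, we find $n$ disjoint Legendrian regular fibers of twisting zero. Choose disjoint fibered neighborhoods $V_i$ of the singular fibers whose boundaries contain one of these fibers each. Make $\partial V_i$ convex, keeping that fiber fixed. The fiber misses the dividing set, and $\xi$ is tight, so the dividing slope is $\infty$. By (T1) we may shrink $V_i$ until it has two dividing curves. By (I3) we may then assume that $\xi$ is $S^1$--invariant outside the $V_i$.

Replace each $V_i$ by an invariant standard solid torus with meridian $0$. This gives an invariant contact structure $\xi_0$ on $M(e_0)$, possibly overtwisted. The cores $K_i$ of the new solid tori are fibers over points of its multicurve $\Gamma$. By (T2), $\xi$ is obtained from $\xi_0$ by Legendrian surgery on knots $L_{i,j}$ formed from the $K_i$ as in the introduction. In view of (I1), it suffices to prove that $\Gamma$ is connected.

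Choose an open book $(F_0,\phi_0)$ supporting $\xi_0$ in which the $K_i$ are homologically nontrivial curves on a page~\cite{Et2}, and push them to distinct pages. Then $\xi$ is supported by $(F,\phi)$ as in~\eqref{e:monodromy}. Cap off every hole with a disk. The twists $\tau_h$ become trivial and each $L_{i,j}$ becomes isotopic to $K_i$. So we obtain the open book
\[
\Bigl(F_0,\ \phi_0\prod_i\tau_{K_i}^{\ell_i}\Bigr).
\]
It supports the contact structure $\xi_1$ given by Legendrian surgery on $\ell_i$ unstabilized push--offs of each $K_i$.

Capping off some, but not all, of the boundary components of an open book for a strongly fillable structure gives an open book for a weakly fillable one~\cite{We2}. Hence $\xi_1$ is tight. (Tightness also follows from~\cite{Ba}.) On the other hand, the push--offs of $K_i$ are fibers over nearby points of $\Gamma$. Legendrian surgery on such a fiber replaces an invariant standard solid torus by another one, with meridian $1$. Thus $\xi_1$ is an invariant contact structure on $M(e_0+\sum\ell_i)$ with the same multicurve $\Gamma$. By (I2), $\Gamma$ is connected.
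\end{proof}

\section{The proof of Theorem~\ref{t:main}}\label{s:proof}

By Propositions~\ref{p:plumbing} and~\ref{p:normal}, it remains to show that $\xi_\D$ is Stein fillable if $\D$ is matched, and that $\D$ is matched if $\xi_\D$ is fillable.

Let $(F,\phi)$ be the open book~\eqref{e:monodromy} for $\xi_\D$. Here $F_0$ is an annulus with core $K$ and $\phi_0=\tau_K^{e_0}$, so $F$ is planar. The holes of the positive stabilizations lie on one side of $K$, which we call the \emph{outside}, and the other holes lie \emph{inside}. We set $\ep_h=1$ for holes outside and $\ep_h=-1$ for holes inside. Let $\PP$ be the monoid of products of right--handed Dehn twists on $F$. If $\phi\in\PP$ then $\xi_\D$ is Stein fillable~\cite{Et2}. Conversely, Wendl~\cite{We1} proved that if a planar open book supports a strongly fillable structure, then its monodromy is a product of right--handed Dehn twists.

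Both directions use the same induction. Let $1/r=[a_1,\dots,a_\ell]$ and $1/r'=[a'_1,\dots,a'_{\ell'}]$, with $a_1=2$, $\ell\geq2$ and $a_1'\geq3$. Join these two legs by a central vertex of weight $-1$ and blow it down. The first vertex of the first leg becomes the new center, and the new legs are given by
\[
1/\tilde r=[a_2,\dots,a_\ell],\qquad
1/\tilde r'=[a_1'-1,a_2',\dots,a'_{\ell'}].
\]
Since $r=1/(2-\tilde r)$ and $1-r'=1/(1+\tilde r')$, we have
\begin{equation}\label{e:blowdown}
r+r'\geq1\quad\Longleftrightarrow\quad\tilde r+\tilde r'\geq1.
\end{equation}

\subsection{Sufficiency of the conditions}

Consider a leg whose stabilizations all have the same sign. Its curves $L_1,\dots,L_\ell$ are disjoint and lie, in this order, on one side of $K$. There are $a_1-1$ holes between $K$ and $L_1$, and $a_j-2$ holes between $L_{j-1}$ and $L_j$. The \emph{word} of the leg is the product of the twists along these curves and around these holes.

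\begin{lem}\label{l:block}
Let $u$ and $u'$ be the words of two such legs, on opposite sides of $K$, with invariants $r$ and $r'$. If $r+r'\geq1$, then $\tau_K^{-1}uu'\in\PP$.
\end{lem}

\begin{proof}
We use induction on the number of holes. One of $r,r'$ is at least $1/2$, so we may assume $a_1=2$. Let $h$ be the hole between $K$ and $L_1$, and choose a hole $h'$ between $K$ and $L_1'$. Let $\tilde K$ be a curve between $K$ and $L_1'$ such that $h'$ is the only hole between $K$ and $\tilde K$. The curves $\tilde K,L_1,h,h'$ bound a four--holed sphere containing $K$. The lantern relation gives
\[
\tau_K^{-1}\tau_{L_1}\tau_h\tau_{h'}=\tau_{\tilde K}^{-1}\tau_C\tau_E,
\]
where $C$ and $E$ are curves in this sphere and $C$ surrounds $h$ and $h'$. All the other twists in $u$ and $u'$ are supported away from its interior.

If $a_1'=2$, then $\tilde K$ is isotopic to $L_1'$. The twist $\tau_{\tilde K}^{-1}$ cancels against $\tau_{L_1'}$, and we are done.

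Otherwise $r'<1/2<r$, so $\ell\geq2$. Remove the pair of pants bounded by $C,h,h'$, and regard $C$ as a hole. Then
\[
\tau_K^{-1}uu'=\tau_{\tilde K}^{-1}\,\tilde u\,\tilde u'\,\tau_E,
\]
where $\tilde u$ and $\tilde u'$ are the words of legs on opposite sides of $\tilde K$ with invariants $\tilde r$ and $\tilde r'$. By~\eqref{e:blowdown} and induction, $\tau_{\tilde K}^{-1}\tilde u\tilde u'$ is a product of right--handed twists.
\end{proof}

Now let $\D$ be matched. If $e_0\geq0$ then $\phi\in\PP$, so let $k=-e_0>0$ and choose $k$ disjoint pairs $(i,j)$ with $r_i^++r_j^-\geq1$. The monoid $\PP$ is invariant under conjugation. Hence inserting a right--handed twist anywhere in a word representing an element of $\PP$ gives another element of $\PP$. We may therefore delete from~\eqref{e:monodromy} everything except $\tau_K^{-k}$ and the words of the $2k$ truncated legs which define the chosen numbers $r_i^+$ and $r_j^-$.

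Mapping classes supported outside $K$ commute with those supported inside, and both commute with $\tau_K$. So what is left has the form
\[
\tau_K^{-k}\,u_1\cdots u_k\,u_1'\cdots u_k',
\]
with the $u_s$ supported outside and the $u_s'$ inside. Let $u_{\sigma(s)}$ be the word paired with $u_s'$. Using the identity $ab=b(b^{-1}ab)$ repeatedly, we can write $u_1\cdots u_k=v_1\cdots v_k$, where $v_s=g_su_{\sigma(s)}g_s^{-1}$ and $g_s$ is supported outside $K$. The expression above equals
\[
\prod_{s=1}^k\tau_K^{-1}v_su_s'
=\prod_{s=1}^k g_s\bigl(\tau_K^{-1}u_{\sigma(s)}u_s'\bigr)g_s^{-1},
\]
which lies in $\PP$ by Lemma~\ref{l:block}. Hence $\xi_\D$ is Stein fillable.

\subsection{Necessity of the conditions}

Assume that $\xi_\D$ is fillable, so that $\phi\in\PP$.

\sh{Algebraic preliminaries}
A mapping class $\psi$ of $F$ has a variation map $H_1(F,\partial F)\to H_1(F)$, $c\mapsto\psi(c)-c$. Since $F$ is planar, mapping classes act trivially on $H_1(F)$, and the variation is additive under composition. We thus get a homomorphism from the mapping class group to the group of quadratic polynomials on $H^1(F)$, which sends $\tau_\gamma$ to $[\gamma]^2$.

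Orient each curve counterclockwise, regarding $F$ as a planar domain whose outer boundary lies outside $K$. Put $y=[K]$ and $z_h=\ep_h[h]$. These classes form a basis of $H_1(F)$. For a set $A$ of holes, write $z(A)=\sum_{h\in A}z_h$. The class of a simple closed curve is a linear form of one of two types:
\[
y+z(A)\quad\text{(\emph{long})},\qquad
\sum_{h\in A}\ep_hz_h\quad\text{(\emph{short})}.
\]
It is long exactly when the curve encloses the inner boundary of $F_0$. In either case we say that the form \emph{contains} the holes in $A$.

Let $H_{i,j}$ be the set of holes used to stabilize $L_{i,1},\dots,L_{i,j}$, so that $[L_{i,j}]=y+z(H_{i,j})$. These sets increase with $j$, and $|H_{i,1}|=a_{i,1}-1\geq1$. Define
\[
Q_i=\sum_{h\in H_{i,\ell_i}}z_h^2+\sum_{j=1}^{\ell_i}\bigl(y+z(H_{i,j})\bigr)^2.
\]
A factorization of $\phi$ into right--handed twists gives an identity
\begin{equation}\label{e:squares}
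e_0y^2+Q_1+\dots+Q_n=\sum_f f^2,
\end{equation}
where $f$ runs over a finite family of long and short forms, with repetitions allowed. From now on we use only this identity.

For a hole $h$ of the $i$--th leg, let $\ell_h$ be the number of indices $j$ with $h\in H_{i,j}$. Let $\LL_h$ be the set of long forms of the family which contain $h$.

\begin{lem}\label{l:count}
Any identity of the form~\eqref{e:squares}, with any number of legs, has the following properties.
\begin{enumerate}
\item[\rm(i)] There are $e_0+\sum\ell_i$ long forms, and $|\LL_h|=\ell_h$.
\item[\rm(ii)] Each hole is contained in exactly one short form. We write $h\sim h'$ if the same short form contains $h$ and $h'$.
\item[\rm(iii)] Let $h,h'$ belong to different legs. If $h\not\sim h'$, then $\LL_h\cap\LL_{h'}=\emptyset$. If $h\sim h'$, then $\ep_h=-\ep_{h'}$ and $|\LL_h\cap\LL_{h'}|=1$.
\item[\rm(iv)] Let $h\neq h'$ belong to the same leg. Then $|\LL_h\cap\LL_{h'}|$ equals $\min(\ell_h,\ell_{h'})$ if $h\not\sim h'$, and $\min(\ell_h,\ell_{h'})-\ep_h\ep_{h'}$ if $h\sim h'$.
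\end{enumerate}
\end{lem}

\begin{proof}
Comparing the coefficients of $y^2$ and of $yz_h$ gives (i). The coefficient of $z_h^2$ on the left is $\ell_h+1$, which gives (ii). Half the coefficient of $z_hz_{h'}$ on the left is $\min(\ell_h,\ell_{h'})$ for holes of the same leg, and $0$ otherwise. On the right it is $|\LL_h\cap\LL_{h'}|$, plus $\ep_h\ep_{h'}$ when $h\sim h'$. This gives (iii) and (iv).
\end{proof}

\sh{Reduction to two legs}
Call a pair of legs $\{i,j\}$ \emph{good} if $-y^2+Q_i+Q_j$ is a sum of squares of long and short forms in the variables of these two legs.

\begin{lem}\label{l:split}
If~\eqref{e:squares} holds, there are at least $-e_0$ disjoint good pairs.
\end{lem}

\begin{proof}
Choose a hole $h_i\in H_{i,1}$ for each $i$, and write $\LL_i=\LL_{h_i}$. Then $|\LL_i|=\ell_i$. Say that two legs $i\neq j$ are \emph{linked} if $h_i\sim h_j$. By Lemma~\ref{l:count}(iii), linked holes have opposite signs, so no three of the $h_i$ are equivalent. Thus the linked pairs are disjoint. Let $p$ be their number. The sets $\LL_i$ and $\LL_j$ share one element if $i$ and $j$ are linked, and are disjoint otherwise. So $\bigcup\LL_i$ has $\sum\ell_i-p$ elements. Call the long forms outside this union \emph{spare}. By Lemma~\ref{l:count}(i) there are exactly $e_0+p$ spare forms.

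Suppose that a long form $f\notin\LL_i$ contains a hole $h$ of the $i$--th leg. Then $h\neq h_i$, and $|\LL_h\cap\LL_i|<\ell_h=\min(\ell_h,\ell_i)$. By Lemma~\ref{l:count}(iv), $h\sim h_i$. If moreover $f\in\LL_j$ for some $j$, then $h\sim h_j$ by Lemma~\ref{l:count}(iii), so $j$ is linked to $i$.

Say that $f$ \emph{spoils} a linked pair $\{i,j\}$ if $f$ is a long form, $f\notin\LL_i\cup\LL_j$, and $f$ contains a hole of one of these two legs. By the last paragraph such an $f$ is spare, and the hole is equivalent to $h_i$ and $h_j$. A form which spoiled two different linked pairs would therefore contain two inequivalent holes from different legs, contrary to Lemma~\ref{l:count}(iii). Hence at most $e_0+p$ linked pairs are spoiled, and at least $-e_0$ are not.

Let $\{i,j\}$ be a linked pair which is not spoiled, and put $c=e_0+\sum_{k\neq i,j}\ell_k$. In~\eqref{e:squares}, set $z_h=0$ for all the holes of the other legs. The left--hand side becomes $cy^2+Q_i+Q_j$. On the right, each long form outside $\LL_i\cup\LL_j$ becomes $y$. The number of these forms is
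\[
e_0+\sum_k\ell_k-(\ell_i+\ell_j-1)=c+1.
\]
Subtracting $(c+1)y^2$ from both sides shows that $\{i,j\}$ is good.
\end{proof}

\sh{Blowing down}
We drop the index $i$, and use primes for the second leg of a pair. The next lemma is a version, for two legs, of the obstruction found in~\cite{Mat}.

\begin{lem}\label{l:two}
If $-y^2+Q+Q'$ is a sum of squares of long and short forms, then $r^++r'^-\geq1$ or $r^-+r'^+\geq1$.
\end{lem}

\begin{proof}
We use induction on the number of holes. The statement is unchanged if we interchange the legs or reverse all the signs. By Lemma~\ref{l:count}(i) there are $\ell+\ell'-1$ long forms.

Let $h\in H_1$ and $h'\in H_1'$. The sets $\LL_h$ and $\LL_{h'}$ have $\ell$ and $\ell'$ elements, so they meet. By Lemma~\ref{l:count}(iii), we have $h\sim h'$ and $\ep_h=-\ep_{h'}$, and the two sets share exactly one element. Therefore
\begin{equation}\label{e:cover}
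\text{every long form lies in }\LL_h\cup\LL_{h'}.
\end{equation}
It follows that the holes of $H_1\cup H_1'$ are all equivalent, that those of $H_1$ have one sign, and that those of $H_1'$ have the other. By Lemma~\ref{l:count}(iv), the sets $\LL_g,\LL_h$ of two distinct holes in $H_1$ share $\ell-1$ elements. Likewise, two distinct holes in $H_1'$ have sets sharing $\ell'-1$ elements.

Suppose $H_1$ contains two holes $g,h$. For every $h'\in H_1'$, the complement of $\LL_{h'}$ has $\ell-1$ elements and lies in $\LL_g\cap\LL_h$ by~\eqref{e:cover}. So it equals $\LL_g\cap\LL_h$. Thus $\LL_{h'}$ does not depend on $h'$, and $|H_1'|=1$. We conclude that one of $H_1,H_1'$ is a single hole. By symmetry we may assume that $H_1=\{h\}$ and $\ep_h=1$. In particular $a_1=2$.

If $|H_1'|=1$ as well, then $r^+\geq1/2$ and $r'^-\geq1/2$, and we are done. Otherwise $a_1'\geq3$. Two holes of $H_1'$ then give two different subsets of size $\ell'$ in a set of size $\ell+\ell'-1$, so $\ell\geq2$. Fix $h'\in H_1'$ and replace $y,z_h,z_{h'}$ by the new coordinates
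\[
\tilde y=y+z_{h'},\qquad\tilde z=z_h-z_{h'},\qquad w=y+z_h+z_{h'}.
\]
We regard $\tilde z$ as the variable of a new positive hole, which replaces $h$ in the first leg. One checks that
\[
-y^2+(y+z_h)^2+z_h^2+z_{h'}^2=-\tilde y^2+\tilde z^2+w^2,
\]
and that $y+z_h=\tilde y+\tilde z$. Hence
\[
-y^2+Q+Q'=-\tilde y^2+\tilde Q+\tilde Q'+w^2.
\]
Here $\tilde Q$ and $\tilde Q'$ belong to legs with continued fractions $[a_2,\dots,a_\ell]$ and $[a_1'-1,a_2',\dots,a'_{\ell'}]$, and the remaining holes keep their signs.

Now look at the sum of squares. Exactly one long form contains both $h$ and $h'$, and it equals $w+z(B)$ for a set $B$ of other holes. By~\eqref{e:cover}, every other long form contains exactly one of $h,h'$. It is therefore a long form in $\tilde y$, $\tilde z$ and the remaining variables. The short form containing $h$ and $h'$ involves them only through $z_h-z_{h'}=\tilde z$, so it is short in the new variables. Comparing the terms linear in $w$ gives $B=\emptyset$. After cancelling $w^2$, we find that $-\tilde y^2+\tilde Q+\tilde Q'$ is a sum of squares of long and short forms.

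The first knots of the two new legs have a positive and a negative stabilization respectively, so $\tilde r^-=\tilde r'^+=0$. By induction, $\tilde r^++\tilde r'^-\geq1$. In particular both numbers are nonzero. The truncated legs which define them are the blow--downs of those which define $r^+$ and $r'^-$. By~\eqref{e:blowdown}, $r^++r'^-\geq1$.
\end{proof}

\sh{The end of the proof}
By Lemma~\ref{l:split} there are at least $-e_0$ disjoint good pairs. By Lemma~\ref{l:two}, each of them can be ordered so that $r_i^++r_j^-\geq1$. Hence $\D$ is matched, and Theorem~\ref{t:main} is proved.\qed

\subsection{The corollaries}

\begin{proof}[Proof of Corollary~\ref{c:pairs}]
If (a) holds, then $M$ has a matched diagram by Theorem~\ref{t:main}. Since $r_i^\pm\leq r_i$, (c) holds.

Suppose (c) holds. In each pair, stabilize one leg only positively and the other only negatively. This gives a matched diagram, so (a) holds. The resulting structure is planar and Stein fillable, and fillings of planar structures have $b_2^+=0$~\cite{Et1}. So (b) holds too.

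If (a) fails, every fillable structure has $t(\xi)<0$, and Corollary~\ref{c:parity} shows that $b_2^+-b_1$ is odd for every filling. A Stein filling of a rational homology sphere has $b_1=0$, so (b) fails.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:brieskorn}]
Let $M=\pm\Si(p_1,\dots,p_n)$ and $A=p_1\cdots p_n$. The denominators $p_i$ of the $r_i$ are pairwise coprime, and $e(M)=\mp1/A$. We claim that $M$ has no matched diagram. If $e_0\geq0$, then $e(M)\geq r_1>1/A$, which is false. If $e_0<0$ and there are $-e_0$ disjoint pairs with $r_i+r_j\geq1$, then for any one of them
\[
e(M)\geq r_i+r_j-1\geq\frac1{p_ip_j}>\frac1A.
\]
The middle inequality holds because coprimality prevents $r_i+r_j$ from being equal to $1$, and the last one because $n\geq3$. This is again false. The claim follows, and Theorem~\ref{t:main} gives (a).

Since $e(-\Si)>0$, part (a) and Corollary~\ref{c:parity} show that $b_2^+-b_1$ is odd for every filling of $-\Si$. So no filling is a rational homology ball. A homology sphere with a pseudoconvex embedding in $\C^2$ bounds an acyclic Stein domain there~\cite{Go}, and (b) follows.

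Finally, a homology sphere of contact type in $\R^4$ is strongly filled by the acyclic domain which it encloses. By (b), the boundary of this domain is not $-\Si$. By~\cite{MT2} it is not $\Si$. This proves (c).
\end{proof}

\end{document}
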